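\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\toba}{\mathfrak B}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\ku}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PSL}{\mathbf{PSL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\PSU}{\mathbf{PSU}}
\newcommand{\SU}{\mathbf{SU}}
\newcommand{\PSp}{\mathbf{PSp}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\POm}{\mathbf{P\Omega}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vt}{\vartheta}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lema}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title[Pointed tensor categories over simple groups]{Pointed finite tensor categories over\\ finite simple groups are semisimple}
\author{Claude}
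\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any finite non-abelian simple group and $\omega$ any $3$-cocycle on $G$. We prove that every non-zero $\omega$-twisted Yetter--Drinfeld module over $G$ has an infinite-dimensional Nichols algebra. Hence every complex pointed finite tensor category with group of invertible objects $G$ is semisimple. The case $\omega=1$ is the conjecture that finite simple groups collapse. The main tool is a trace formula, which turns three non-commuting conjugate elements with product $1$ into an obstruction that does not depend on the cocycles.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
A finite group $G$ \emph{collapses} if $\ku G$ is the only finite-dimensional complex pointed Hopf algebra with group of group-likes $G$. The series of papers containing \cite{ACG3} is guided by the conjecture that all finite non-abelian simple groups collapse \cite[Conjecture 1.2]{AC}.

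The natural setting for this question is that of tensor categories. There the group comes with an associator $\omega\in Z^3(G,\ku^\times)$, and Yetter--Drinfeld modules are replaced by objects of the Drinfeld center $\Zc(G,\omega)$ of $\mathrm{Vec}_G^\omega$. We answer the question in this generality, with no exceptional group or associator.

\begin{theorem}\label{thm:main}
Let $G$ be a finite non-abelian simple group, $\omega\in Z^3(G,\ku^\times)$ and $0\neq V\in\Zc(G,\omega)$. Then $\dim\toba(V)=\infty$.
\end{theorem}

\begin{proof}
We may assume that $V$ is simple. By the classification of finite simple groups, one of Propositions \ref{prop:lie}, \ref{prop:alt} and \ref{prop:spor} applies.
\end{proof}

\begin{theorem}\label{thm:cat}
Let $G$ be a finite non-abelian simple group.
\begin{enumerate}
\item[(a)] Every pointed finite tensor category over $\ku$ whose group of invertible objects is $G$ is semisimple.
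\item[(b)] Let $H$ be a finite-dimensional complex Hopf algebra whose coradical $H_0$ is a Hopf subalgebra. If the category of $H_0$-comodules is Morita equivalent to $\mathrm{Vec}_G^\omega$ for some $\omega$, then $H=H_0$. In particular $G$ collapses.
\end{enumerate}
\end{theorem}

\begin{proof}
A category as in (a) is the category of comodules over a finite-dimensional pointed coquasi-Hopf algebra $H$ \cite{EGNO}. In both cases the graded object of the coradical filtration of $H$ is a bosonization $R\#H_0$, where $R$ is a connected graded Hopf algebra in a category equivalent to some $\Zc(G,\omega)$; see \cite{AP} for (a). The subalgebra generated by $R^1$ maps onto $\toba(R^1)$. So $R^1=0$ by Theorem \ref{thm:main}, and $H=H_0$.
\end{proof}

\subsection{}
For $\omega=1$, collapse was proved for the alternating groups in \cite{AFGV1}, for most sporadic groups in \cite{AFGV2}, and for the Suzuki and Ree groups in \cite{CC}. For the Chevalley groups other than $\PSL_2(q)$, $q\equiv3\bmod 4$, the proof was completed in \cite{AC}, building on \cite{ACG1,ACG3,ACG5,ACG7} and the other papers of that series. The cases listed as open in \cite{AC} are $\PSL_2(q)$ with $q\equiv 3\bmod 4$, the Steinberg groups, $Fi_{22}$, $B$ and $M$. The first of them already appears in \cite[Theorem 1.2]{ACG3}.

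An associator can change the answer to questions of this kind. Li's classification in rank two \cite{Li1} contains finite-dimensional Nichols algebras with no untwisted counterpart. His theorem does show that the rack criteria of types C and D survive twisting. We use it, together with the published lists of classes that escape these criteria and that of type F. Our task is to treat those classes, and the semisimple classes of the Steinberg groups.

\subsection{}
Our main tool is Theorem \ref{thm:trace}: a finite-dimensional Nichols algebra is spanned, in positive degrees, by commutators twisted by one specific scalar. The proof is a braided version of the trace formula of Larson and Radford \cite{LR}. In diagonal type the statement can be read off the Shapovalov determinant \cite{HY}. In degree three it forbids most solutions of $xyz=e$ in the support (Proposition \ref{prop:triple}). This argument takes place in the component of group degree $e$, where the ribbon twist is trivial for every $\omega$. It needs no proper non-abelian subrack, so it reaches the sober classes of \cite{ACG3}.

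Small classes are handled in positive characteristic, where part of $\omega$ disappears. Here we adapt the degeneration method of \cite{HMV,AHV} and the semisimplification method of \cite{AAHLRV}.

We make no claim about Gelfand--Kirillov dimension or about base fields of positive characteristic.

\subsection*{Notation}
The identity of a group is $e$, and $\Oc_x^M$ is the orbit of $x$ under conjugation by $M$. An element is \emph{real} if it is conjugate to its inverse. The multiplication, comultiplication and antipode of a Hopf algebra are $\mu$, $\Delta$ and $S$.

\section{Preliminaries on racks and twisted modules}

\subsection{Twisted Yetter--Drinfeld modules}\label{subsec:yd}
We take $\omega$ normalized, with values in roots of unity. An object of $\Zc(G,\omega)$ is a finite-dimensional $G$-graded space $V$ with a projective action such that $g\cdot V_h=V_{ghg^{-1}}$; see \cite[\S2]{Li1} for formulas. The braiding is $c(v\otimes w)=g\cdot w\otimes v$ for $v\in V_g$. The category is ribbon, categorical dimensions are the usual ones, and the twist $\theta$ acts on $V_g$ as $g$. In particular $\theta$ is the identity in degree $e$.

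If $V$ is simple, then its support is a conjugacy class $\Oc$ and $\theta_V$ is a scalar $\vt$. The braid group permutes the summands $V_{x_1}\otimes\dots\otimes V_{x_n}$ of $V^{\otimes n}$ through the Hurwitz action on $\Oc^n$. The full twist acts as $\vt^{-n}\theta$. We write $\toba^n(V)=V^{\otimes n}/J^n$, where $J^n$ is the kernel of the quantum symmetrizer.

We use the following standard facts.
\begin{itemize}
\item If $H\le G$, an $H$-stable graded subspace $W$ of $\bigoplus_{h\in H}V_h$ is an object of $\Zc(H,\omega)$, and $\toba(W)\subset\toba(V)$.
\item If $W$ is a subobject of the primitives of a finite-dimensional braided Hopf algebra, then $\dim\toba(W)<\infty$.
\item For a prime $p$, a graded $G$-stable lattice in $V$ gives a twisted module over $\overline{\F}_p$ with the same support. Ranks of symmetrizers cannot increase under reduction, so finite dimension of the Nichols algebra is preserved.
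\end{itemize}

We say that a class $\Oc$ \emph{falls down} if $\dim\toba(V)=\infty$ for every $\omega$ and every simple $V\in\Zc(G,\omega)$ with support $\Oc$.

\subsection{Types C, D and F}
We recall the definitions from \cite{AFGV1,ACG1,ACG3}. A class $\Oc$ is
\begin{itemize}
\item of type C if there are $H\le G$ and non-commuting $r,s\in\Oc\cap H$ such that $\Oc_r^H$ and $\Oc_s^H$ are distinct and generate $H$, and either both have more than $2$ elements or one has more than $4$;
\item of type D if there are $r,s\in\Oc$, not conjugate in $\langle r,s\rangle$, with $(rs)^2\ne(sr)^2$;
\item of type F if it contains four elements that pairwise do not commute and are pairwise not conjugate in the group they generate.
\end{itemize}
It is \emph{kthulhu} if it is of none of these types.

\begin{theorem}[{\cite[Theorem A]{Li1}}]\label{thm:li}
Let $V,W\in\Zc(H,\omega)$ be simple objects whose supports generate the finite non-abelian group $H$. Suppose that $c_{W,V}c_{V,W}\neq\id$ and $\dim\toba(V\oplus W)<\infty$. Then the support of $V\oplus W$ is one of the five racks occurring in the untwisted classification \cite{HV}. The sizes of the two supports are $(4,1)$, $(2,2)$, $(3,1)$, $(3,2)$ or $(4,2)$, up to order. \qed
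\end{theorem}

\begin{prop}\label{prop:CDF}
A class of type C, D or F falls down.
\end{prop}

\begin{proof}
Restrict to the subgroup in the definition and choose a simple summand over each of the relevant orbits. Type C contradicts the sizes in Theorem \ref{thm:li}. The five racks in that theorem support finite-dimensional untwisted Nichols algebras, so none is of type D \cite[Theorem 3.6]{AFGV1}.

In the twisted setting too, a tuple of simple objects with finite-dimensional Nichols algebra has a finite Cartan graph; see \cite{Li1,Li2} and the references there. Type F would give one whose Dynkin diagram is the complete graph on four vertices. This is excluded by \cite{CH2}, as in \cite[Theorem 2.8]{ACG1}.
\end{proof}

The next lemma is a variant of \cite[Theorem 2.3]{AC}.

\begin{lema}\label{lem:C}
Let $x,y\in\Oc$ commute and normalize a subgroup $M\ne\{e\}$. If $[M,x]=[M,y]=M$ and $y\notin\Oc_x^M$, then $\Oc$ is of type C. In particular $\Oc$ is of type C in the following cases.
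\begin{enumerate}
\item[(a)] Some $x\in\Oc$ normalizes but does not centralize a $p$-group $U$, with $p\nmid\ord x$, and $x\neq x^j\in\Oc$ for some $j$.
\item[(b)] Commuting elements $x,y\in\Oc$ normalize a non-trivial central product $M$ of quasi-simple groups, neither centralizes any factor, and $y\notin\Oc_x^M$.
\end{enumerate}
\end{lema}

\begin{proof}
Put $H=M\langle x,y\rangle$. Then $\Oc_x^H=\Oc_x^M$ generates $M\langle x\rangle$, and likewise for $y$. So the two orbits are distinct and generate $H$. Since $y$ does not centralize $M$, it does not centralize $\Oc_x^M$. If $|\Oc_x^M|\le2$, then $\Oc_x^M$ generates an abelian group and $[M,x]$ is trivial, which is false. The same holds for $y$.

For (a), take $M=[U,x]$ and $y=x^j$. In (b), a factor not contained in $[M,x]$ would be centralized by $x$.
\end{proof}

\subsection{Stars}
In this subsection the field is arbitrary and there is no associator.

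\begin{lema}\label{lem:star}
Let $M_0,\dots,M_r$ be absolutely simple Yetter--Drinfeld modules over a finite group. For distinct $i,j\ge1$, assume that $c^2=\id$ on $M_i\otimes M_j$ and $c^2\ne\id$ on $M_i\otimes M_0$. Let $m_i\geq1$ be maximal with $(\operatorname{ad}M_i)^{m_i}M_0\neq0$. If $r\ge4$, or if $r\geq 2$ and $m_1=m_2\ge2$, then $\dim\toba(M_0\oplus\dots\oplus M_r)=\infty$.
\end{lema}

\begin{proof}
Otherwise the tuple has a finite root system \cite{HS}, with simple roots $\alpha_0,\dots,\alpha_r$. The reflections at $1,\dots,r$ commute. Hence $\alpha_0+\sum_{i\in I}m_i\alpha_i$ is a root for each $I\subset\{1,\dots,r\}$. Moreover, every positive root $k\alpha_0+\sum n_i\alpha_i$ other than $\alpha_1,\dots,\alpha_r$ has $k\geq1$ and $0\le n_i\le km_i$, as one sees by reflecting it at $i$.

A subspace $L$ spanned by roots meets the root system in a parabolic subsystem \cite[Theorem 2.4]{CH1}. So the positive roots in $L$ span a simplicial cone, and the roots on its edges are a basis of $L\cap\Z^{r+1}$.

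If $r\ge4$, let $L$ be spanned by $\alpha_0$, $m_1\alpha_1+m_2\alpha_2$ and $m_3\alpha_3+m_4\alpha_4$. Its positive roots span the cone over a square, a contradiction. If $m_1=m_2=m\ge2$, let $L$ be spanned by $\alpha_0$ and $\alpha_1+\alpha_2$. The roots on the edges are $\alpha_0$ and $\alpha_0+m(\alpha_1+\alpha_2)$, and they span a sublattice of index $m$.
\end{proof}

\section{The trace criterion}

\subsection{Twisted commutators}
Write $\gamma_n=c_{V,V^{\otimes(n-1)}}$, an endomorphism of $V^{\otimes n}$. Its $n$-th power is the full twist.

\begin{theorem}\label{thm:trace}
Let $\Zc$ be a complex ribbon fusion category with positive dimensions, whose only invertible object is the unit. Let $V\in \Zc$ be simple, with twist $\vt$. If $\toba(V)$ is finite-dimensional, then
\[
V^{\otimes n}=(\id-\vt\gamma_n)(V^{\otimes n})+J^n\qquad\text{for all }n\ge1.
\]
\end{theorem}

\begin{proof}
Put $B=\toba(V)$ and let $N$ be its top degree. Then $B^N$ is the object of integrals of $B$, so it is invertible \cite{BKLT}. Fix $\Lambda:\mathbf1\to B^N$ and a homogeneous $\lambda:B\to\mathbf 1$ with $\lambda\Lambda=1$.

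For $t\in\ku$, let $S_t$ act as $t^nS$ on $B^n$. Put $D_t=(\id\otimes S_t)\Delta$ and $\phi_t=\mu D_t$. Since $V$ is primitive and $S\mu=\mu c(S\otimes S)$, on $V\otimes B$ we have
\begin{equation}\label{eq:D}
D_t\mu=\big(\mu\otimes\id-t(\id\otimes\mu)c_{V,B\otimes B}\big)(\id\otimes D_t).
\end{equation}
Composing with $\mu$ gives
\begin{equation}\label{eq:phi}
\phi_t\mu=\mu(\id-tc_{V,B})(\id\otimes\phi_t).
\end{equation}

Let $C=D_1\Lambda:\mathbf 1\to B\otimes B$. Compose \eqref{eq:D} for $t=1$ with $\id\otimes\Lambda$. The left side vanishes, and naturality of $c$ gives
\[
(\mu\otimes\id)(\id\otimes C)=(\id\otimes\mu)(C\otimes\id)
\]
on $V$, hence on $B$. Also $(\lambda\otimes\id)C$ is the unit of $B$. Thus $\lambda\mu$ is a Frobenius form with copairing $C$.

It follows that $\lambda\mu(\id\otimes f)C=\operatorname{tr}(f\sigma)$ for all $f\in\operatorname{End}B$, where $\sigma$ is the Nakayama automorphism or its inverse \cite{FS}. Now $\sigma$ is a graded algebra automorphism and $B$ is generated by the simple object $V$. So $\sigma$ acts on $B^n$ as $\nu^n$ for some scalar $\nu$, and
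\begin{equation}\label{eq:kappa}
\lambda\phi_t\Lambda=\sum_{n=0}^N(\nu t)^n\dim B^n.
\end{equation}

We compute $\nu$ from the coefficient of $t$, which is $-\lambda\mu\Delta_{N-1,1}\Lambda$. Since $B^{N+1}=0$,
\[
0=\Delta_{N,1}\mu(\Lambda\otimes\id_V)=\Lambda\otimes\id_V+(\mu\otimes\id)(\id\otimes c_{V,V})(\Delta_{N-1,1}\Lambda\otimes\id_V).
\]
Take the partial trace over the last factor. The partial trace of $c_{V,V}$ is $\vt$, so
\[
(\dim V)\Lambda+\vt\,\mu\Delta_{N-1,1}\Lambda=0.
\]
Hence $\nu=\vt^{-1}$, and \eqref{eq:kappa} gives $\lambda\phi_\vt\Lambda=\dim B\neq0$.

By \eqref{eq:phi}, the kernel of $\phi_\vt$ is a graded left ideal. Every non-zero graded left ideal contains $B^N$, because $\lambda\mu$ is non-degenerate. So $\phi_\vt$ is injective, hence bijective. By \eqref{eq:phi} again, $\mu(\id-\vt c_{V,B})$ maps $V\otimes B^{n-1}$ onto $B^n$. This is the assertion.
\end{proof}

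\emph{From now on $G$ is non-abelian simple and $V\in\Zc(G,\omega)$ is simple, with support $\Oc$ and twist $\vt$. We assume that $\dim\toba(V)<\infty$ and seek a contradiction.}

Since $G$ is perfect and has trivial center, Theorem \ref{thm:trace} applies. For $n=1$ it gives $\vt\ne1$; in particular $\Oc\neq\{e\}$. For $n=2$, as $J^2=\ker(\id+c)$, it gives
\begin{equation}\label{eq:two}
\text{if $\vt^{-1}$ is an eigenvalue of $c_{V,V}$, then $\vt=-1$.}
\end{equation}

\subsection{Triples with product $e$}

\begin{prop}\label{prop:triple}
Suppose that $\vt^3\ne1$. Let $x,y,z\in\Oc$ satisfy $xyz=e$ and $xy\neq yx$. Then either $\langle x,y\rangle\simeq\mathbb A_4$ and $\ord x=3$, or $\langle x,y\rangle\simeq\SL_2(3)$ and $\ord x=6$.
\end{prop}

\begin{proof}
Let $H=\langle x,y\rangle$ and $a=\dim V_x$. Let $\Omega$ be the Hurwitz orbit of $(x,y,z)$ and $U\subset V^{\otimes3}$ the sum of the corresponding summands. Any two entries of a triple in $\Omega$ generate $H$, so they do not commute.

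Put $R=\ker(\id+c)\subset V\otimes V$. The kernel of $T(V)/(R)\to\toba(V)$ in degree $3$ consists of primitive elements, so $S^2$ fixes it. But $S^2$ is induced by the full twist, which acts on $U$ as $\vt^{-3}\ne1$. Therefore $J^3\cap U=(R\otimes V+V\otimes R)\cap U$. Since $\gamma_3(V\otimes R)=R\otimes V$, Theorem \ref{thm:trace} yields
\begin{equation}\label{eq:U}
U=(\id-\vt\gamma_3)U+\big((R\otimes V)\cap U\big).
\end{equation}

On $U$ we have $(\vt\gamma_3)^3=\theta=\id$. Also $\gamma_3$ fixes no triple in $\Omega$, since a fixed triple has two equal entries. So the cokernel of $\id-\vt\gamma_3$ on $U$ has dimension $a^3|\Omega|/3$.

Consider the orbits of the first braid generator on $\Omega$. Each contributes at most $a^3$ to $\dim\big((R\otimes V)\cap U\big)$. Each has length at least $3$, and the orbit of $(r,s,t)$ has length $3$ exactly when $rsr=srs$. By \eqref{eq:U}, all of them have length $3$. Applying $\gamma_3$, we see that each of the pairs $(x,y)$, $(y,z)$, $(z,x)$ satisfies the braid relation.

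Thus $x,y,z$ are conjugate in $H$, and $\varepsilon=z^3=(xy)^{-3}$ is central in $H$. So $x^3=y^3=\varepsilon$. The group $H/\langle\varepsilon\rangle$ is a non-cyclic quotient of
\[
\langle x,y\mid x^3,\ (xy)^3,\ xyx=yxy\rangle\simeq\mathbb A_4,
\]
hence is $\mathbb A_4$. In $H/[H,H]$ we have $\varepsilon=xyz=e$, so $\varepsilon\in[H,H]\cap Z(H)$. Therefore $H$ is $\mathbb A_4$ or its double cover.
\end{proof}

\subsection{Abelian techniques}
Let $A\le G$ be abelian. The one-dimensional objects of $\Zc(A,\omega)$, which we call \emph{lines}, form an abelian group, written additively. The twist is a quadratic form $Q$ on this group, and its associated bicharacter $b$ is the double braiding. Both are trivial on lines of degree $e$.

A sum of lines $v_i$ has a Nichols algebra of the same dimension as the diagonal braiding with vertex labels $Q(v_i)$ and edge labels $b(v_i,v_j)$. To see this, lift the grading to a free abelian group, on which every quadratic form comes from a bicharacter.

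Part (b) below is a twisted form of the results on real and quasi-real elements recalled in \cite[\S4.1]{ACG3}.

\begin{lema}\label{lem:ab}
Let $x\in\Oc$ have order $n$.
\begin{enumerate}
\item[(a)] $\vt^{n^2}=1$.
\item[(b)] Suppose that $x$ is real and $n>2$, or that $x^j\in\Oc$ for some $j$ of order $r\geq3$ modulo $n$. Then $\vt=-1$, and so $n$ is even.
\end{enumerate}
\end{lema}

\begin{proof}
Take $A=\langle x\rangle$. Each $V_y$ with $y\in A\cap\Oc$ is a sum of lines with $Q=\vt$. Let $v$ and $v'$ be such lines, of degrees $x$ and $x^k$. The lines $nv$, $nv'$ and $v'-kv$ have degree $e$. This gives (a), and also
\begin{equation}\label{eq:edge}
b(v,v')^{n^2}=1,\qquad b(v,v')^k=\vt^{k^2+1}.
\end{equation}
As $k$ is prime to $n$, these equations determine $b(v,v')$ and show that it is a power of $\vt$.

Suppose that $x^k\ne x$ and $b(v,v')=\vt^{-2}$. Then $c$ has the eigenvalues $\pm\vt^{-1}$ on $v\otimes v'\oplus v'\otimes v$, so $\vt=-1$ by \eqref{eq:two}. With $k=-1$, this settles the real case.

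In the other case choose lines $v_i$ of degree $x^{j^i}$, for $i\in\Z/r$. Their braiding is of Cartan type, with symmetric Cartan matrix. This matrix is of finite type by \cite{H1}. So the common value of the $b(v_i,v_{i+1})$ is $1$ or $\vt^{-1}$. The second value would give a cycle in the Dynkin diagram. Hence $\vt^{j^2}=\vt^{-1}$, and \eqref{eq:edge} with $k=j^2$ gives $b(v_0,v_2)=\vt^{-2}$. So $\vt=-1$.
\end{proof}

\begin{lema}\label{lem:three}
Let $Y\subset\Oc$ be a set of commuting elements of order $3$. Assume that the $N_G(Y)$-orbit of every edge of the complete graph on $Y$ contains a cycle. Assume also that $\prod_{y\in Y}y^{n_y}=e$ for some integers $n_y$ with $3\nmid\sum n_y^2$. Then $\Oc$ falls down.
\end{lema}

\begin{proof}
Here $\vt\ne1$ is a ninth root of unity. Over $\langle y\rangle$, the space $V_y$ is a sum of copies of one line, any two joined by an edge labelled $\vt^2$. So $\dim V_y\le2$ by \cite{H1}. Projective irreducible representations of $A=\langle Y\rangle$ have $3$-power dimension. Hence each $V_y$ is a sum of lines over $A$, and these form a connected diagram.

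All edge labels between such lines have $3$-power order. By the rank two table in \cite{H2}, every non-trivial edge is then labelled $\vt^{-1}$. So the whole diagram is of Cartan type and has no cycle. By the first hypothesis, no edge joins $V_y$ to $V_z$ for $y\ne z$. Choosing lines $v_y\subset V_y$, we get $1=Q(\sum n_yv_y)=\vt^{\sum n_y^2}$, a contradiction.
\end{proof}

\section{Reduction to positive characteristic}

\subsection{Normalized $p$-subgroups}

\begin{prop}\label{prop:deg}
Let $x\in\Oc$ normalize a $p$-subgroup $P$, with $p\nmid\ord x$. Let $E$ be an $x$-invariant elementary abelian quotient of $P$, and $r=\dim_{\F_p}[E,x]$. Then $\Oc$ falls down in each of the following cases:
\begin{enumerate}
\item[(a)] $p$ is odd and $r\ge2$;
\item[(b)] $p=2$ and $r\ge4$;
\item[(c)] $p\ge5$, $r\ge1$ and $x$ is an involution.
\end{enumerate}
\end{prop}

\begin{proof}
Let $n=\ord x$, $H=P\rtimes\langle x\rangle$ and $\Bbbk=\overline\F_p$. Let $W$ be the reduction to $\Bbbk$ of the part of $V$ supported on $\Oc_x^P$.

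Every class in $H^3(H,\Bbbk^\times)$ is inflated from $\langle x\rangle$. It therefore vanishes on the central extension $\widetilde H=P\rtimes\langle\tilde x\rangle$, where $\tilde x$ has order $n^2$. The orbit $\Oc_{\tilde x}^P$ maps bijectively onto $\Oc_x^P$, so we can lift the grading of $W$ to $\widetilde H$ without changing the braid group actions. Thus we may regard $W$ as an ordinary Yetter--Drinfeld module over $\widetilde H$, and $A=\toba(W)\#\Bbbk\widetilde H$ is a finite-dimensional Hopf algebra.

Let $I$ be the Hopf ideal of $A$ generated by $W$ and the elements $g-1$, $g\in P$. The graded Hopf algebra of the $I$-adic filtration is a bosonization $R\#\Bbbk\langle\tilde x\rangle$, with
\[
R^1=W_P\oplus\big(P/\Phi(P)\otimes\Bbbk\big).
\]
The space of coinvariants $W_P$ is non-zero and has degree $\tilde x$. The second summand has degree $e$, and $\tilde x$ acts on it by conjugation.

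So $R^1$ contains a diagonal braiding whose diagram is a star with $r$ leaves. The center has a label $q_0$ with $q_0^{n^2}=1$, the leaves are labelled $1$, and the edges are labelled by the non-trivial eigenvalues of $x$ on $E$. Its Nichols algebra is finite-dimensional. In the notation of Lemma \ref{lem:star}, all $m_i$ equal $p-1$. That lemma gives (a) and (b).

In case (c), keep one leaf. The edge is labelled $-1$ and $q_0^4=1$. The Cartan entry at the center is $-1$, $-2$ or $1-p$, according as $q_0$ is $-1$, $\pm\sqrt{-1}$ or $1$. Both reflections preserve the diagram. The product of the two Cartan entries is at least $p-1\geq4$, so the root system is infinite.
\end{proof}

\subsection{Symplectic transvections over $\F_2$}

\begin{prop}\label{prop:sp2}
The class of transvections in $\Sp_{2n}(2)$, $n\ge3$, falls down.
\end{prop}

\begin{proof}
By restriction we may assume $n=3$. Write $t_v$ for the transvection along $v$. The centralizer of a transvection $y$ is generated by $y$ and the $30$ other transvections commuting with $y$, which form one class in it. By Theorem \ref{thm:li}, $c^2=\id$ on $V_y\otimes V_z$ for each of these $z$. So each $z$ acts on $V_y$ by a scalar, and $\dim V_y=1$. Now reduce modulo $2$ and let $B$ be the Nichols algebra over $\Bbbk=\overline\F_2$.

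Fix independent orthogonal vectors $a,b$. Let $u$ be the involution $v\mapsto v+\langle v,a\rangle b+\langle v,b\rangle a$, and $K=C_G(u)$. We use the functor of \cite{AAHLRV}, adapted to the associator as follows.

For a twisted module $M$ over $\Bbbk$ and $g\in K$, the square of the action of $u$ on $M_g$ is a scalar. There is a unique rescaling $\tilde u$ of this action with $\tilde u^2=1$. Put
\[
\overline M=\bigoplus_{g\in K}\ker(1+\tilde u|_{M_g})\big/\operatorname{im}(1+\tilde u|_{M_g}).
\]
The action of $K$ commutes with $\tilde u$ up to scalars. These scalars are $1$ because $\tilde u$ is unipotent, so $K$ acts on $\overline M$.

Let $gh\in K$. If $g\notin K$, then $u$ permutes the summands $M_g\otimes N_h$ freely, so they contribute nothing to $\overline{M\otimes N}$. If $g,h\in K$, then $\tilde u$ acts on $M_g\otimes N_h$ as $\tilde u\otimes\tilde u$, by uniqueness. By the K\"unneth formula, $M\mapsto\overline M$ is a braided monoidal functor to twisted modules over $K$. So $\overline B$ is a finite-dimensional braided Hopf algebra.

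The lines $V_{t_b}$ and $V_{t_{a+b}}$ give primitive lines in $\overline B$. Next, let $v$ be one of the $16$ vectors with $\langle v,a\rangle=0$ and $\langle v,b\rangle=1$. Then $u$ exchanges the commuting transvections $t_v$ and $t_{v+a}$. The space $V_{t_v}V_{t_{v+a}}$ is a $u$-stable direct summand of $B^2$ of dimension one, and has degree $g_v=t_vt_{v+a}$. It gives a line in $\overline B$, which is primitive because $t_v\notin K$.

We have $g_v(w)=w+\langle w,v\rangle a+\langle w,a\rangle(v+a)$. So there are eight elements $g_v$, and they commute. Conjugation by $g_v$ exchanges $t_b$ and $t_{a+b}$. Conjugation by $t_b$ or $t_{a+b}$ exchanges $g_v$ and $g_{v+b}$. Thus these ten elements generate a $2$-group $P$, and they split into five classes of $P$.

Over $\Bbbk$, the associator is trivial on $P$, and so are all characters of its subgroups. The ten primitive lines therefore span five simple modules as in Lemma \ref{lem:star}, with $r=4$ and $M_0$ supported on $\{t_b,t_{a+b}\}$. This is a contradiction.
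\end{proof}

\section{Groups of Lie type}

Let $G$ be of Lie type over $\F_q$, in characteristic $p$. We leave to Section \ref{sec:other} the Tits group and the groups isomorphic to alternating groups. We regard $\PSL_3(2)$, $G_2(2)'$ and ${}^2G_2(3)'$ as $\PSL_2(7)$, $\PSU_3(3)$ and $\PSL_2(8)$.

By Proposition \ref{prop:CDF} we may assume that $\Oc$ is kthulhu. We use the following consequences of the published tables.
\begin{enumerate}
\item[(K1)] \cite{ACG1,ACG3,ACG5} A non-semisimple kthulhu class in a Chevalley or Steinberg group consists of transvections in $\PSp_{2n}(q)$, $n\ge1$, or of transvections in $\PSU_n(q)$ with $q$ even, or of images of transvections under the graph automorphism of $\Sp_4(q)$ with $q$ even.
\item[(K2)] \cite[Theorem 1.6]{AC} A semisimple kthulhu class in a Chevalley group other than $\PSL_2(q)$ is irreducible in $\PSL_n(q)$ with $n$ an odd prime, or has odd order in $E_8(q)$, or meets a proper parabolic subgroup of a group of type $B_n$, $C_2$ or $D_4$.
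\item[(K3)] \cite{CC} A kthulhu class in a Suzuki or Ree group has odd order or consists of involutions.
\end{enumerate}

Write $G=O^{p'}(\mathbb G^F)$ with $\mathbb G$ adjoint, and let $W$ be the Weyl group; see \cite{MT,GLS} for the standard facts below. Let $x\in\Oc$ be semisimple. If $-1\in W$, then $x$ is real. In a Chevalley group $x^q\in\Oc$. In the remaining types ${}^2A_n$, ${}^2D_{2k+1}$ and ${}^2E_6$, we have $x^{-q}\in\Oc$. The unipotent radical of a proper parabolic subgroup contains its own centralizer in $G$.

\subsection{Semisimple classes in $\PSL_2(q)$}

\begin{lema}\label{lem:psl2}
Every semisimple class in $\PSL_2(q)$ falls down.
\end{lema}

\begin{proof}
Semisimple involutions are of type C or D \cite[\S3.2]{ACG3}. Let $x\in\Oc$ have order $n>2$. It is real, so $\vt=-1$, and $n$ is even by Lemma \ref{lem:ab}. In particular $q$ is odd.

Choose a lift of $x$ to $\SL_2(q)$ with trace $t\ne-1$; note that $t\neq0,\pm2$. By \cite{Ma}, there are $A,A'\in\SL_2(q)$ such that $A$, $A'$ and $AA'$ all have trace $t$. The trace of their commutator is $2-(t-2)^2(t+1)\ne2$. The commutator is not $-1$ either, since $t\ne0$. So the images of $A$, $A'$ and $(AA')^{-1}$ form a non-commuting triple in $\Oc$ with product $e$. As $n\ne 3$ and $\PSL_2(q)$ has no quaternion subgroup, this contradicts Proposition \ref{prop:triple}.
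\end{proof}

\subsection{Involutions and unipotent classes}

\begin{lema}\label{lem:inv}
Every class of involutions in $G$ falls down.
\end{lema}

\begin{proof}
Let $x\in\Oc$. In a Suzuki or Ree group, $x$ lies in a subgroup ${}^2B_2(q)$ or $\PSL_2(q)$ with $q\geq 8$. There it inverts an element of prime order at least $5$, so Proposition \ref{prop:deg}(c) applies.

Let $G$ be a Chevalley or Steinberg group with $q$ even. By (K1), $x$ lies in a subgroup $\SL_2(q)$, and for $q\ge4$ we conclude in the same way. For $q=2$, either Proposition \ref{prop:sp2} applies or $x$ is a transvection in $\SU_3(2)\le\PSU_n(2)$. In the second case $x$ inverts the Frattini quotient of $O_3(\SU_3(2))=3^{1+2}$, and Proposition \ref{prop:deg}(a) applies. This also settles the involutions of $\PSp_4(3)\simeq\PSU_4(2)$.

Let $q$ be odd. By Lemma \ref{lem:psl2}, we may assume that $\mathbb G$ has rank at least $2$. Then $C_{\mathbb G}(x)^\circ$ is not a torus. Choose a maximally split maximal torus of it. Let $\mathbb S\neq\{e\}$ be the split part of this torus, and $\eta$ a generic cocharacter of $\mathbb S$. Put
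\[
\Sigma=\{\text{roots }\alpha:\ \alpha(x)=-1,\ \langle\alpha,\eta\rangle>0\}.
\]
This set is $F$-stable. It is non-empty, because $x$ does not centralize the unipotent radical $U$ of the parabolic subgroup defined by $\eta$. So $x$ inverts an element of order $p$, and we are done if $p\ge5$.

Let $p=3$, and filter $U$ by the values of $\eta$ on roots. If $q>3$, or if $F$ moves a root in $\Sigma$, then the $(-1)$-eigenspace of $x$ on some layer has $\F_3$-dimension at least $2$. If $\Sigma$ contains two $F$-stable roots, their root subgroups generate a non-cyclic $3$-group whose Frattini quotient is inverted by $x$. In both cases Proposition \ref{prop:deg}(a) applies.

So let $q=3$ and $\Sigma=\{\alpha\}$. Then $\alpha^\vee$ is a cocharacter of $\mathbb S$. Every root $\beta\ne\pm\alpha$ with $\beta(x)=-1$ vanishes on $\mathbb S$, and so is orthogonal to $\alpha$. Hence $\alpha$ is not a sum of two roots that both make an acute angle with it. This forces $\alpha$ to be a short root in type $B_n$. Then all long roots are trivial on $x$ and all short roots take the value $-1$. So $C_{\mathbb G}(x)^\circ$ has type $D_n$, and $\dim\mathbb S\ge n-1$. But all short roots other than $\pm\alpha$ vanish on $\mathbb S$, so $\dim\mathbb S=1$. Thus $G=\PSp_4(3)$, which was treated above.
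\end{proof}

\begin{lema}\label{lem:unip}
Every non-semisimple class in $G$ falls down.
\end{lema}

\begin{proof}
By (K1), (K3) and Lemma \ref{lem:inv}, it remains to treat transvections in $\PSp_{2n}(q)$ with $q$ odd, and unipotent elements of ${}^2G_2(q)$.

A transvection $x$ is conjugate to $x^j$ whenever $j$ is a non-zero square in $\F_q$. So Lemma \ref{lem:ab}(b) applies unless $q=3^f$ with $f$ odd. In that case we use Lemma \ref{lem:three}.

If $f\ge3$, let $Y$ be the intersection of $\Oc$ with a root subgroup of $\SL_2(q)$, or one orbit of its torus on this intersection. It has $(q-1)/2$ elements, permuted regularly by a group of odd order. This gives the condition on cycles. The relations among the elements of $Y$ form a subspace of $\F_3^Y$ of dimension $|Y|-f>|Y|/2$. The form $\sum n_y^2$ cannot vanish on such a subspace.

If $f=1$, then $n\ge2$. Take independent orthogonal vectors $a,b$, and let $Y$ consist of the transvections in $\Oc$ along $a$, $b$, $a+b$ and $a-b$. Their product is $e$, and $\mathbf{GL}_2(3)$ permutes them as $\mathbb S_4$.

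In ${}^2G_2(q)$, an element of order $3$ is real or lies in a subgroup $\PSL_2(q)$, so the arguments above apply. A class of elements of order $9$ meets a Sylow $3$-subgroup in a generating set, so it contains non-commuting $r,s$ generating a $3$-group. They are not conjugate in $\langle r,s\rangle$, and their classes there have at least $3$ elements. So the class is of type C.
\end{proof}

\subsection{Semisimple classes meeting a proper parabolic subgroup}

\begin{lema}\label{lem:par}
A semisimple class that meets a proper parabolic subgroup falls down.
\end{lema}

\begin{proof}
Let $x\in\Oc$ lie in a proper parabolic subgroup with unipotent radical $U$. By Lemma \ref{lem:inv} we may assume $\ord x>2$. By Lemma \ref{lem:C}(a), no power of $x$ other than $x$ lies in $\Oc$. So $x$ is not real. By (K2), $G$ has type ${}^2A_n$, ${}^2D_{2k+1}$ or ${}^2E_6$, and $x^{q+1}=e$.

The root system is simply laced, so the first layer $E$ of $U$ is an $\F_q$-space on which $\langle x\rangle$ acts faithfully and linearly. Hence $x$ has an eigenvalue $\zeta\ne\pm1$ on $E$, and also the eigenvalue $\zeta^q=\zeta^{-1}$. So $\dim_{\F_q}[E,x]\ge2$, and Proposition \ref{prop:deg} applies unless $q=2$.

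Let $q=2$, so that $\ord x=3$. Elements of order $3$ in ${}^2E_6(2)$ are real \cite{At}. The group $\PSU_4(2)\simeq\PSp_4(3)$ is covered by the other lemmas of this section and by the argument above, applied in characteristic $3$. In the remaining classical groups, suppose that $x$ stabilizes a totally isotropic (singular, in the orthogonal case) subspace $L$. Then $E'=\operatorname{Hom}(L^\perp/L,L)$ is a quotient of the corresponding unipotent radical. By Proposition \ref{prop:deg}(b), it suffices to choose $L$ with $\dim_{\F_2}[E',x]\ge4$.

In $\POm^-_{2n}(2)$, $n\ge5$, the element $x$ has no non-zero fixed vector, since it is not real. So it defines a Hermitian structure over $\F_4$. An isotropic $\F_4$-line $L$ gives $\dim_{\F_2}[E',x]=2n-4$.

In $\PSU_n(2)$, $n\ge5$, suppose first that $x$ has a lift of order $3$. Let $k$ be the codimension of its largest eigenspace. Inside this eigenspace take an isotropic line $L$ if $k\ge2$, and a totally isotropic plane $L$ if $k=1$. Then $\dim_{\F_4}[E',x]\ge2$. If the lifts have order $9$, then $9\mid n$, and an invariant totally isotropic $L$ of dimension $3$ gives $\dim_{\F_4}[E',x]\ge6$.
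\end{proof}

\subsection{Anisotropic classes}
Let $x\in\Oc$ lie in no proper parabolic subgroup. Then $|C_G(x)|$ is prime to $p$, and $\mathbb T=C_{\mathbb G}(x)^\circ$ is an anisotropic maximal torus. The stabilizer of $x$ in $W$ embeds in the fundamental group of $\mathbb G$.

\begin{lema}\label{lem:small}
Let $G$ be a Steinberg group and $x$ as above. If $x$ is not real and $x^{q^2}=x$, then $\Oc$ is of type C.
\end{lema}

\begin{proof}
We first record a sufficient condition:
\begin{equation}\label{eq:suff}
q\ge4,\qquad |\Oc\cap\mathbb T|\ge3,\qquad F\text{ sends some root $\alpha$ to }-\alpha.
\end{equation}
Indeed, $\pm\alpha$ define a subgroup $M\simeq\SL_2(q)$ or $\PSL_2(q)$ normalized by $\mathbb T^F$. We have $\Oc_x^M\cap\mathbb T\subset\{x,s_\alpha(x)\}$, and no element of $\Oc$ centralizes $M$. So Lemma \ref{lem:C}(b) applies.

\emph{Case 1: $G=\PSU_n(q)$.} A lift $\mathtt x$ of $x$ has distinct eigenvalues, and their orbits under $\lambda\mapsto\lambda^{-q}$ have odd length. So $x^{q^2}=x$ gives $\mathtt x^{-q}=z\mathtt x$, with $z$ a central scalar of odd order $d$. Thus $\mathtt x=\diag(\mathtt x_1,\dots,\mathtt x_k)$, where $\mathtt x_i$ has characteristic polynomial $X^d-\delta_i$. The $\delta_i$ are distinct $(q+1)$-th roots of unity with product $1$. If $k\le2$, then $x$ is real. So $k\ge3$.

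Suppose $d>1$. Then no $\delta_i$ equals $1$, so $q>2$. Apply Lemma \ref{lem:C}(b) with $M=\SU_d(q)$ acting on the first block and $y=\diag(\mathtt x_1,z\mathtt x_2,\mathtt x_3,\dots,\mathtt x_k)$.

Suppose $d=1$. If $q\le3$, the only possible set of eigenvalues is $\{1,\pm\sqrt{-1}\}$, and $x$ is real. So $q\ge4$. For $n\ge4$ we have $|\Oc\cap\mathbb T|\ge(n-1)!$. For $n=3$ we have $|\Oc\cap\mathbb T|\geq6$, unless the eigenvalues are the cube roots of $1$, when $x$ is real. So \eqref{eq:suff} holds.

\emph{Case 2: $G=\POm^-_{2n}(q)$, $n\geq5$ odd.} A lift $\mathtt x$ to the orthogonal group lies in a product of cyclic groups of orders $q^{d_i}+1$, with $\sum d_i=n$. It satisfies $\mathtt x^{q^2}=\pm\mathtt x$, so regularity forces $d_i\le2$. Some $d_i$ equals $1$, so the sign is $+$, and then all $d_i$ equal $1$. Thus $F$ negates all roots and $|\Oc\cap\mathbb T|\ge|W|/4$. Regularity gives $q\ge4$. So \eqref{eq:suff} holds.

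\emph{Case 3: $G={}^2E_6(q)$.} Let $\varphi$ be the automorphism of the root system induced by $F$. It has no non-zero fixed vector, and $\varphi^2\in W$ fixes $x$. The stabilizer of $x$ in $W$ is trivial, or is generated by a conjugate of the rotation of the extended Dynkin diagram. The fixed space of this rotation is a plane spanned by a subsystem of type $A_2$. In either case $\varphi^2$ fixes a subsystem of type $A_2$ pointwise, and $\varphi$ acts on it as $-1$. Its Weyl group meets the stabilizer of $x$ trivially, so $|\Oc\cap\mathbb T|\ge6$. A regular element has order at least the Coxeter number $12$, so $q^2-1\ge12$. So \eqref{eq:suff} holds.
\end{proof}

\begin{lema}\label{lem:anis}
A class that meets no proper parabolic subgroup falls down.
\end{lema}

\begin{proof}
By Lemmata \ref{lem:psl2} and \ref{lem:inv}, we may assume that $G\ne\PSL_2(q)$ and $n=\ord x>2$. Suppose that $G$ is not a Steinberg group. By (K2) and (K3), $n$ is odd, and $x$ is real or is irreducible in $\PSL_\ell(q)$ with $\ell$ an odd prime. In the last case $x^q\neq x$, since otherwise a lift would have the reducible characteristic polynomial $X^\ell-1$. So $q$ has order $\ell$ modulo $n$. Lemma \ref{lem:ab}(b) gives a contradiction in all these cases.

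Let $G$ be a Steinberg group. By Lemma \ref{lem:small}, $x$ is real or $-q$ has order at least $3$ modulo $n$. So $\vt=-1$, $n$ is even and $q$ is odd.

Gow's theorem \cite[Theorem 2]{Go} states that the product of two classes with centralizers of order prime to $p$ contains every non-trivial semisimple element. So there are $y,z\in\Oc$ with $xyz=e$.

Suppose that $xy\ne yx$. By Proposition \ref{prop:triple}, $n=6$ and $x$ acts non-trivially on the quaternion subgroup $M$ of $\langle x,y\rangle\simeq\SL_2(3)$. As $n=6$, the element $x$ is real. Lemma \ref{lem:C} applies to $x$, $x^{-1}$ and $M$.

Suppose that $xy=yx$, and put $u=x^{n/2}$. The three involutions $u$, $y^{n/2}$, $z^{n/2}$ have product $e$, so $y^{n/2}\ne u$. Hence $y\in C_G(u)$ is not conjugate to $x$ in $C_G(u)$. Let $M$ be the product of the components of $C_G(u)$. These are of Lie type in characteristic $p$, so neither $x$ nor $y$ centralizes any of them. By \cite[Table 4.5.1]{GLS}, $M$ is non-trivial unless $G$ is $\PSU_3(3)$ or $\PSU_4(3)$. So Lemma \ref{lem:C}(b) applies outside these two groups.

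In $\PSU_4(3)$ the anisotropic elements have order $7$, because the four fourth roots of unity have product $-1$. In $\PSU_3(3)$ we may take $x=\diag(1,\sqrt{-1},-\sqrt{-1})$. Then Lemma \ref{lem:C} applies to $x$, $x^{-1}$ and the subgroup $M=\SU_2(3)$ acting on the first two coordinates.
\end{proof}

Lemmata \ref{lem:unip}, \ref{lem:par} and \ref{lem:anis} cover all classes, so we have proved the following.

\begin{prop}\label{prop:lie}
Every conjugacy class in a simple group of Lie type, other than the Tits group and the alternating groups, falls down. \qed
\end{prop}

\section{Alternating and sporadic groups}\label{sec:other}

\begin{prop}\label{prop:alt}
Every conjugacy class in $\mathbb A_m$, $m\ge5$, falls down.
\end{prop}

\begin{proof}
By \cite[Theorem 4.1]{AFGV1}, a non-trivial class that is not of type D has one of the cycle types
\[
(1^k,3),\quad(3^2),\quad(p),\quad(1,p),\quad(1,2^2),\quad(1^2,2^2),\quad(2^4),\quad(2^2,3),
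\]
with $p\geq5$ prime. The first four are excluded by Lemma \ref{lem:ab}(b), since a $p$-cycle $x$ is conjugate to $x^j$ for every non-zero square $j$ modulo $p$. Elements of the next two types invert a $5$-cycle, so Proposition \ref{prop:deg}(c) applies. The class $(2^4)$ is the class of transvections in $\SL_4(2)\simeq\mathbb A_8$, which is of type C \cite[\S2.3]{ACG3}.

The class $(2^2,3)$ in $\mathbb A_7$ is real, so $\vt=-1$. It contains
\[
x=(123)(45)(67),\qquad y=(146)(27)(35),\qquad xy=(15)(26)(347).
\]
The group $\langle x,y\rangle$ is non-abelian and has order divisible by $7$. This contradicts Proposition \ref{prop:triple}.
\end{proof}

\begin{prop}\label{prop:spor}
Every conjugacy class in a sporadic group or in the Tits group falls down.
\end{prop}

\begin{proof}
By \cite{AFGV2,FaV}, the non-trivial classes not known to be of type D are among those in Table \ref{tab:spor}. The class data used below are in \cite{At}.

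\begin{table}[ht]
\caption{Sporadic classes not known to be of type D.}\label{tab:spor}
\begin{tabular}{|c|l|}
\hline
(i) & classes of odd order that are real, or contain $x$ and $x^j$\\
& with $j$ of order at least $3$ modulo $\ord x$\\ \hline
(ii) & $2A$ in ${}^2F_4(2)'$, $J_2$, $Co_2$, $Fi_{22}$, $Fi_{23}$, $B$\\ \hline
(iii) & $8A,B$ in $M_{11}$;\quad $22A,B$ in $Fi_{22}$;\quad $46A,B$ in $B$;\\
& $32A,B$, $46A,B$, $92A,B$, $94A,B$ in $M$\\ \hline
\end{tabular}
\end{table}

The classes in (i) are excluded by Lemma \ref{lem:ab}(b).

In (ii), the involutions in ${}^2F_4(2)'$ and $J_2$ invert an element of order $5$. The other four classes contain lifts of the transvections of a subgroup $\PSU_6(2)$ or $2.\PSU_6(2)$. So they invert the Frattini quotient of a subgroup $3^{1+2}$. Proposition \ref{prop:deg} applies in both cases.

In (iii), $3\nmid\ord x$, so $\vt^3\ne1$ by Lemma \ref{lem:ab}(a). Put $C=C_G(x)$. The number of pairs $(y,z)\in\Oc^2$ with $xyz=e$ is
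\[
N=\frac{|G|}{|C|^2}\sum_{\chi\in\operatorname{Irr}G}\frac{\chi(x)^3}{\chi(1)}.
\]
At most $|C|$ of these pairs commute with $x$. By Proposition \ref{prop:triple}, it suffices to show that $N>|C|$.

For $M_{11}$, the character table gives $N=112$ and $|C|=8$. In the other groups we use $\sum_\chi|\chi(x)|^2=|C|$.

For $B$ and $M$ we have $|C|\le200$, and all non-trivial degrees are at least $4371$. So the non-trivial characters contribute at most $200^{3/2}/4371<0.7$ to the sum, in absolute value.

For $Fi_{22}$ we have $|C|=22$. The character of degree $78$ is rational, so its value at $x$ has absolute value $k\le4$. All other non-trivial degrees are at least $429$. The contribution is at most $k^3/78+(21-k^2)^{3/2}/429<0.9$.

In all three groups $N\ge|G|/(10|C|^2)>|C|$.
\end{proof}

\begin{thebibliography}{AAHLRV}

\bibitem[AAHLRV]{AAHLRV} N. Andruskiewitsch, I. Angiono, I. Heckenberger, S. Lentner, C. Reiher, L. Vendramin, \emph{Higher Fomin--Kirillov algebras are infinite-dimensional}, arXiv:2610.10144.

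\bibitem[AC]{AC} N. Andruskiewitsch, G. Carnovale, \emph{Hopf algebras over Chevalley groups}, arXiv:2603.12428.

\bibitem[ACG1]{ACG1} N. Andruskiewitsch, G. Carnovale, G. A. Garc\'ia, \emph{Finite-dimensional pointed Hopf algebras over finite simple groups of Lie type I. Non-semisimple classes in $\PSL_n(q)$}, J. Algebra 442 (2015).

\bibitem[ACG3]{ACG3} \bysame, \emph{III. Semisimple classes in $\PSL_n(q)$}, arXiv:1506.06794.

\bibitem[ACG5]{ACG5} \bysame, \emph{V. Mixed classes in Chevalley and Steinberg groups}, arXiv:1812.11566. The unipotent classes are treated in Parts II and IV, arXiv:1412.7397 and arXiv:1612.07964.

\bibitem[ACG7]{ACG7} \bysame, \emph{VII. Semisimple classes in $\PSL_n(q)$ and $\PSp_{2n}(q)$}, J. Algebra 639 (2024), 354--397.

\bibitem[AFGV1]{AFGV1} N. Andruskiewitsch, F. Fantino, M. Gra\~na, L. Vendramin, \emph{Finite-dimensional pointed Hopf algebras with alternating groups are trivial}, Ann. Mat. Pura Appl. 190 (2011), 225--245.

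\bibitem[AFGV2]{AFGV2} \bysame, \emph{Pointed Hopf algebras over the sporadic simple groups}, J. Algebra 325 (2011), 305--320.

\bibitem[AHV]{AHV} N. Andruskiewitsch, I. Heckenberger, L. Vendramin, \emph{Pointed Hopf algebras of odd dimension and Nichols algebras over solvable groups}, arXiv:2411.02304.

\bibitem[AP]{AP} A. Ardizzoni, A. Pavarin, \emph{Bosonization for dual quasi-bialgebras and preantipode}, J. Algebra 390 (2013).

\bibitem[At]{At} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker, R. A. Wilson, \emph{Atlas of finite groups}, Oxford, 1985.

\bibitem[BKLT]{BKLT} Yu. Bespalov, T. Kerler, V. Lyubashenko, V. Turaev, \emph{Integrals for braided Hopf algebras}, J. Pure Appl. Algebra 148 (2000).

\bibitem[CC]{CC} G. Carnovale, M. Costantini, \emph{Finite-dimensional pointed Hopf algebras over finite simple groups of Lie type VI. Suzuki and Ree groups}, arXiv:1906.11685.

\bibitem[CH1]{CH1} M. Cuntz, I. Heckenberger, \emph{Finite Weyl groupoids of rank three}, Trans. Amer. Math. Soc. 364 (2012).

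\bibitem[CH2]{CH2} \bysame, \emph{Finite Weyl groupoids}, J. Reine Angew. Math. 702 (2015).

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, \emph{Tensor categories}, Amer. Math. Soc., 2015.

\bibitem[FaV]{FaV} F. Fantino, L. Vendramin, \emph{On twisted conjugacy classes of type D in sporadic simple groups}, Contemp. Math. 585 (2013), 247--259.

\bibitem[FS]{FS} J. Fuchs, C. Stigner, \emph{On Frobenius algebras in rigid monoidal categories}, Arab. J. Sci. Eng. 33 (2008).

\bibitem[GLS]{GLS} D. Gorenstein, R. Lyons, R. Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., 1998.

\bibitem[Go]{Go} R. Gow, \emph{Commutators in finite simple groups of Lie type}, Bull. London Math. Soc. 32 (2000).

\bibitem[H1]{H1} I. Heckenberger, \emph{The Weyl groupoid of a Nichols algebra of diagonal type}, Invent. Math. 164 (2006).

\bibitem[H2]{H2} \bysame, \emph{Classification of arithmetic root systems}, Adv. Math. 220 (2009), 59--124.

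\bibitem[HMV]{HMV} I. Heckenberger, E. Meir, L. Vendramin, \emph{Finite-dimensional Nichols algebras of simple Yetter--Drinfeld modules (over groups) of prime dimension}, Adv. Math. 444 (2024).

\bibitem[HS]{HS} I. Heckenberger, H.-J. Schneider, \emph{Hopf algebras and root systems}, Amer. Math. Soc., 2020.

\bibitem[HV]{HV} I. Heckenberger, L. Vendramin, \emph{The classification of Nichols algebras over groups with finite root system of rank two}, J. Eur. Math. Soc. 19 (2017).

\bibitem[HY]{HY} I. Heckenberger, H. Yamane, \emph{Drinfel'd doubles and Shapovalov determinants}, Rev. Un. Mat. Argentina 51 (2010).

\bibitem[LR]{LR} R. G. Larson, D. E. Radford, \emph{Finite dimensional cosemisimple Hopf algebras in characteristic 0 are semisimple}, J. Algebra 117 (1988).

\bibitem[Li1]{Li1} B. Li, \emph{Classification of finite-dimensional Nichols algebras of rank two in twisted Yetter--Drinfeld categories}, arXiv:2609.09812.

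\bibitem[Li2]{Li2} \bysame, \emph{Reflections of Nichols algebras in braided monoidal categories}, arXiv:2611.08900.

\bibitem[Ma]{Ma} A. M. Macbeath, \emph{Generators of the linear fractional groups}, Proc. Sympos. Pure Math. 12 (1969).

\bibitem[MT]{MT} G. Malle, D. Testerman, \emph{Linear algebraic groups and finite groups of Lie type}, Cambridge, 2011.

\end{thebibliography}
\end{document}
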